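\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{euscript,amsmath,amssymb,enumitem,url}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm-nono}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=5ex}

\let\mbb\mathbb
\let\dta\delta
\let\ges\geqslant
\let\les\leqslant
\let\veps\varepsilon
\newcommand{\eE}{{\EuScript E}}
\newcommand{\eF}{{\EuScript F}}
\newcommand{\eG}{{\EuScript G}}
\newcommand{\eJ}{{\EuScript J}}
\newcommand{\eK}{{\EuScript K}}
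\newcommand{\eL}{{\EuScript L}}
\newcommand{\eN}{{\EuScript N}}
\newcommand{\eO}{{\EuScript O}}
\newcommand{\eQ}{{\EuScript Q}}
\newcommand{\eT}{{\EuScript T}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Complete intersections in subexponential degree]{Chern roots and complete intersections\\ in subexponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth subvariety of $\mbb P^\ell$ of codimension at most four and degree at most $\exp(\veps\ell^{1/8})$ has the Chern classes of a complete intersection, for $\ell$ large. It is a complete intersection unless its normal bundle is unstable and two of its Chern roots are large and nearly equal. The same holds in rational homogeneous varieties. The arithmetic input is the recently obtained zero-free half-plane for Dirichlet $L$-functions. Without that input, we prove Hartshorne's conjecture in codimension two for almost all degrees up to $\exp(\ell^{\theta})$, for every $\theta<1/2$.
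\end{abstract}

\maketitle

\section*{Introduction}

According to a conjecture of Hartshorne~\cite{hart-conj}, a smooth subvariety $X\subset\mbb P^\ell$ of codimension less than $\ell/3$ should be a complete intersection. This is known when the degree $d_X$ is small. In arbitrary codimension, the bounds of Barth--Van de Ven~\cite{bvdv}, Bertram--Ein--Lazarsfeld~\cite{bel} and Park~\cite{park} were recently improved by Fedorov~\cite{fed}, who settled the range $d_X<\dim X$. In codimension two, Ran~\cite{ran} and Holme--Schneider~\cite{hs} reach degrees of order $\ell^2$. Halic~\cite{halic} posed the same question for subvarieties of a rational homogeneous variety $G/P$ of rank $\ell$, and obtained bounds of the same order.

Here we study degrees which exceed every power of $\ell$. The conjecture contains two assertions:
\begin{itemize}[leftmargin=4ex]
\item a numerical one: the Chern roots of the normal bundle of $X$ are integers $a_1,\dots,a_\dta$;
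\item a geometric one: $X$ is cut out by equations of degrees $a_1,\dots,a_\dta$.
\end{itemize}
Our main result proves the first assertion throughout a range of subexponential size, and proves the second in this range outside a thin set of degrees. We work over $\mbb C$.

\begin{thm-nono}[cf.~\ref{thm:num},~\ref{thm:ci},~\ref{cor:density}]
There are absolute constants $\veps>0$ and $\ell_0$ with the following property. Let $\ell\ges\ell_0$ and let $X\subset\mbb P^\ell$ be a smooth subvariety of codimension $2\les\dta\les4$, with
$$
d_X\les\exp(\veps\,\ell^{1/8}).
$$
\begin{enumerate}
\item The Chern roots of $\eN_{X/\mbb P^\ell}$ are positive integers $a_1\les\dots\les a_\dta$. Thus $X$ has the degree, the Hilbert polynomial and the Chern numbers of a complete intersection.
\item If the normal bundle is semi-stable, $X$ is a complete intersection.
\item If $X$ is not a complete intersection, then $\ell^{7/8}<a_m\les a_{m+1}<(1+\ell^{-7/8})\,a_m$ for some $m$. The degrees compatible with this form a proportion at most $\ell^{-3/4}$ of the range.
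\end{enumerate}
The same holds in $G/P$, where $G$ is simple of rank $\ell$ and $P$ is maximal, provided that $[X]$ and the Chern classes of the normal bundle are integer multiples of powers of the hyperplane class.
\end{thm-nono}

The closest earlier results concern stable normal bundles in codimension two. For these, Schneider~\cite{sch} and Holme--Schneider~\cite{hs} gave lower bounds for the degree, and Halic~\cite{halic} obtained a bound of order $\ell^4$ from a quadratic estimate for the discriminant of rank-two bundles on projective spaces. Part (ii) replaces $\ell^4$ by $\exp(\veps\ell^{1/8})$, and Corollary~\ref{cor:bundles} does the same for the discriminant.

Part (i) comes from reading Schwarzenberger's conditions one prime at a time. In rank two, the fact that the discriminant $c_1^2-4c_2$ is a square modulo the small primes is found in Ellia--Franco--Gruson~\cite{efg}. In general, nearly all small primes split completely in the field generated by the Chern roots. This is incompatible with the zero-free half-plane $\re s>7/8$ for Dirichlet $L$-functions established in the preprint~\cite{qrh}, on which the theorem above depends. We use $\dta\les4$ only to know that this field is solvable. A zero-free half-plane for all Dedekind zeta functions would give the theorem in every codimension, and we state the results accordingly.

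Parts (ii) and (iii) rest on a criterion valid in any codimension, Theorem~\ref{thm:crit}. It replaces the splitting of the normal bundle, required by Faltings~\cite{falt-krit} and Halic~\cite{halic}, by inequalities between its slopes and its Chern roots. If one asks only for almost all degrees, the large sieve can take the place of~\cite{qrh}, and the range becomes longer.

\begin{thm-nono}[cf.~\ref{thm:sieve}]
Fix $0<\theta<1/2$. Let $G/P$ be as before, with $\ell$ large, and let $D\les\exp(\ell^\theta)$. For all integers $1\les d\les D$, with $O(D^{1/2}+D\,\ell^{\theta-1/2})$ exceptions, every smooth subvariety of $G/P$ of class $d\cdot[\eO_{G/P}(1)]^2$ is a complete intersection.
\end{thm-nono}

These results fall short of the full conjecture, even in the ranges above. Our arguments do not exclude a subvariety with unstable normal bundle and the Chern classes of a complete intersection of type $(a,b)$, where $a$ is large and $b/a$ is close to one.


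\section{Subvarieties with real Chern roots}\label{sct:crit}

\begin{notation}\label{not:XV}
Throughout, $V=G/P$, where $G$ is a complex simple group of rank $\ell$ and $P$ is a maximal parabolic subgroup; this includes $V=\mbb P^\ell$. We write $\eO_V(1)$ for the ample generator of $\Pic(V)$ and $\chi$ for its first Chern class. We fix $\dta\ges2$ and consider a smooth, connected subvariety $X\subset V$ of codimension $\dta$, with normal bundle $\eN$.

The rank $\ell$ is always large in terms of $\dta$, and of the parameters $\sigma,\theta$ when these occur. Implied constants depend only on $\dta,\sigma,\theta$.
\end{notation}

We shall use the following known facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=7ex]
\item\label{F1}
One has $\dim V\ges\ell$, and $\eN$ is globally generated, as a quotient of $\eT_V|_X$.
\item\label{F2}
The variety $X$ is simply connected and $\Pic(X)=\mbb Z\cdot\eO_X(1)$. This is the Barth--Lefschetz theorem for homogeneous varieties~\cite{svdv}. The \emph{degree} of a sheaf on $X$ will be the integer $k$ for which its determinant is $\eO_X(k)$.
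\item\label{F3}
Let $\hat V$ be the formal completion of $V$ along $X$. For all $t\in\mbb Z$,
$$
H^0(\hat V,\eO_{\hat V}(t))=H^0(V,\eO_V(t)),\qquad H^i(\hat V,\eO_{\hat V}(t))=0\quad\text{for }1\les i\les\dta.
$$
Indeed, Faltings~\cite{falt-homog} proved that $\cd(V\setminus X)\les\dim V-\ell+2\dta$ (see also~\cite[Section 2.1]{halic}). By~\cite[Theorem III.3.4]{hart-ample}, a vector bundle on $V$ and its completion then have the same cohomology in degrees at most $\dta$. Line bundles on $V$ have no intermediate cohomology.
\end{enumerate}

\begin{assumption}\label{asmp}
We always suppose that there are integers $c_1,\dots,c_\dta$ and $d_X$ such that, in rational cohomology,
$$
[X]=d_X\cdot\chi^\dta,\qquad c_i(\eN)=c_i\cdot\chi^i,\quad 1\les i\les\dta.
$$
The self-intersection formula gives $c_\dta=d_X$. We call $d_X$ the \emph{degree} of $X$. The \emph{Chern roots} of $X$ are the complex roots $a_1,\dots,a_\dta$ of
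$$
f_X(T):=T^\dta-c_1T^{\dta-1}+\dots+(-1)^\dta c_\dta .
$$
\end{assumption}

\begin{remark}\label{rmk:asmp}
\begin{enumerate}
\item
For $V=\mbb P^\ell$ the assumption always holds. Indeed, for a smooth $Y\subset\mbb P^n$ of codimension $\dta$, the restriction $H^j(\mbb P^n;\mbb Z)\to H^j(Y;\mbb Z)$ is bijective for $j\les n-2\dta$, by the theorem of Barth and Larsen~\cite{lars}.
\item
For $\dta=2$ it reduces, by~\ref{F2}, to the condition on $[X]$ imposed in~\cite{halic}.
\item
Since $\eN$ is globally generated, we have $c_i\ges0$, and $c_\dta>0$. Hence the real Chern roots are positive.
\end{enumerate}
\end{remark}

The second half of the next proof is the lifting argument of Faltings~\cite{falt-krit}, in the form used in~\cite[Section 1]{halic}. The point is that a suitable filtration of $\eN$ is enough for it to work. Fedorov~\cite{fed} uses similar inequalities, for quotient bundles over all curves in $X\subset\mbb P^\ell$.

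\begin{theorem}\label{thm:crit}
Suppose that the Chern roots $a_1\les\dots\les a_\dta$ are real and that, for $1\les m<\dta$,
\begin{equation}\label{eq:quot}
\deg\eQ\ges a_1+\dots+a_m\quad\text{for every torsion-free quotient $\eQ$ of $\eN$ of rank $m$.}
\end{equation}
Then the $a_i$ are integers and $X$ is a complete intersection of type $(a_1,\dots,a_\dta)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the slopes.} Let $\eG_1,\dots,\eG_s$ be the Harder--Narasimhan factors of $\eN$, of ranks $r_j$ and slopes $\mu_1>\dots>\mu_s$. List the slopes, with multiplicities $r_j$, as $b_1\les\dots\les b_\dta$. We have
\begin{equation}\label{eq:major}
b_1+\dots+b_m\ges a_1+\dots+a_m,\qquad 0\les m\les\dta,
\end{equation}
with equality for $m=\dta$. At the vertices of the Harder--Narasimhan polygon this is~\eqref{eq:quot}. Between two vertices, the left-hand side is linear in $m$ and the right-hand side is convex. Summation by parts now gives $\sum b_i(a_i-b_i)\ges0$, and therefore
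$$
\sum a_i^2-\sum b_i^2\ges\sum(a_i-b_i)^2.
$$
Put $N=\dim X$. Bogomolov's inequality~\cite{hl} reads
$$
2\ch_2(\eG_j)\cdot\chi^{N-2}\les 2\ch_2(\eG_j^{\vee\vee})\cdot\chi^{N-2}\les r_j\mu_j^2\cdot\chi^N .
$$
Adding over $j$, we get $\sum a_i^2\les\sum b_i^2$. Hence $a_i=b_i$ for all $i$, and the inequalities above are equalities. The $a_i$ are rational algebraic integers, so they are integers.\smallskip

\noindent\emph{Step 2: the filtration.} By the equalities just found, $\eG_j^{\vee\vee}/\eG_j$ is supported in codimension at least three, and $\eG_j^{\vee\vee}(-\mu_j)$ is a semi-stable reflexive sheaf with $c_1=0$ and $\ch_2\cdot\chi^{N-2}=0$. Such a sheaf is an iterated extension of stable vector bundles with vanishing Chern classes~\cite[Theorem 2]{simp}, and these are flat by the Kobayashi--Hitchin correspondence. As $X$ is simply connected, we obtain $\eG_j^{\vee\vee}\cong\eO_X(\mu_j)^{\oplus r_j}$.

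Thus, on an open set $U$ whose complement has codimension at least three, $\eN$ is an iterated extension of $\eO(a_\dta),\dots,\eO(a_1)$. For a vector bundle $\eF$ on $X$ one has $H^1(X,\eF)=H^1(U,\eF)$, so the successive extensions prolong to $X$. The resulting vector bundle agrees with $\eN$ on $U$, hence on $X$. We get sub-bundles
$$
\eN=\eK_0\supset\eK_1\supset\dots\supset\eK_\dta=0,\qquad \eK_{j-1}/\eK_j\cong\eO_X(a_j).
$$

\noindent\emph{Step 3: the equations.} We construct integral complete intersections $Y_j\supset X$ of type $(a_1,\dots,a_j)$, smooth along $X$, with $\eN_{X/Y_j}=\eK_j$. We start from $Y_0=V$. Suppose that $Y_j$ is constructed, with $j<\dta$. Let $\eJ$ be the ideal of $X$ in $Y_j$, and put $a=a_{j+1}$.

The surjection $\eK_j\to\eO_X(a)$ is a section of $(\eJ/\eJ^2)(a)$. For $k\ges2$, the bundle
$$
(\eJ^k/\eJ^{k+1})(a)=(\Sym^k\eK_j^\vee)(a)
$$
is an iterated extension of line bundles of degree at most $(1-k)a<0$. Its first cohomology vanishes by Kodaira's theorem. So our section lifts to a section of $\eO(a)$ on the completion of $Y_j$ along $X$.

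Apply~\ref{F3} to the completed Koszul resolution of $\eO_{Y_j}(a)$. It shows that the formal section is induced by some $v\in H^0(V,\eO_V(a))$. The divisor $Y_{j+1}:=Y_j\cap\{v=0\}$ is a complete intersection which contains $X$, is smooth along $X$, and satisfies $\eN_{X/Y_{j+1}}=\eK_{j+1}$.

Each component of $Y_{j+1}$ has dimension at least $\dta$, so it meets $X$, because $[X]=d_X\chi^\dta$. Hence $Y_{j+1}$ is irreducible and generically reduced. Being Cohen--Macaulay, it is integral. For $j=\dta$ we obtain $Y_\dta=X$.
\end{proof}

To verify~\eqref{eq:quot}, we attach a sequence of intersection numbers to each quotient. In rank two, the positivity of a bundle is compared with its maximal destabilizing subsheaf in a related way by Mu\~noz--Occhetta--Sol\'a Conde~\cite{mos}.

Let $g$ be a polynomial. We say that a sequence $t_0,\dots,t_n$ is \emph{$g$-recurrent} if the linear form $T^j\mapsto t_j$ vanishes on the multiples of $g$ of degree at most $n$.

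\begin{lemma}\label{lm:seq}
Let $\eQ$ be a torsion-free quotient of $\eN$ of rank $m\ges1$ and degree $k$, and let $1\les n\les\dim X$. There is a real sequence $s_0,\dots,s_n$, with
$$
s_0=1,\qquad s_1=k,\qquad 0\les s_j\les k^j,
$$
which is recurrent for the polynomial $g_m(T):=\prod_{|I|=m}\big(T-\sum_{i\in I}a_i\big)$.
\end{lemma}

\begin{proof}
The map $\bigwedge^m\eN\to\eO_X(k)$ is surjective in codimension one. Let $\pi:\tilde X\to X$ be a smooth birational model on which its image generates a line bundle $\eL$. Then $\eL$ is a quotient of $\pi^*\bigwedge^m\eN$, so it is globally generated. With $N=\dim X$, put
$$
s_j:=\frac{c_1(\eL)^j\cdot\pi^*\chi^{N-j}}{\chi^N}\ges0 .
$$
We have $s_1=k$, since $\eL$ and $\pi^*\eO_X(k)$ differ by an exceptional divisor. The bound $s_j\les s_1^j$ is the Khovanskii--Teissier inequality~\cite[Corollary 1.6.3]{laz}. Finally, $\eL\otimes\pi^*\bigwedge^m\eN^\vee$ has a nowhere vanishing section, so its top Chern class
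$$
\prod_{|I|=m}\Big(c_1(\eL)-\sum_{i\in I}a_i\cdot\pi^*\chi\Big)
$$
is zero. This gives the recurrence.
\end{proof}

\begin{lemma}\label{lm:rec}
Let $g$ have degree $R$, where $1\les R<n$, and real roots, all at least $B>0$. Suppose $t_0,\dots,t_n$ is $g$-recurrent and $|t_j|\les M\kappa^j$ for all $j$, where $0\les\kappa\les B$. Then
$$
|t_0|\les M\,(4n)^R\,(\kappa/B)^{n-R}.
$$
\end{lemma}

\begin{proof}
Normalize $g(0)=1$. The coefficient of $T^j$ in the power series $1/g$ lies between $0$ and $(j+1)^{R-1}B^{-j}$. Let $u$ be the truncation of this series in degree $n-R$. Then
$$
gu=1+\sum_{j=n-R+1}^{n}e_jT^j,\qquad |e_j|\les 2^Rn^{R-1}B^{-j}.
$$
The recurrence gives $t_0=-\sum e_jt_j$, and the estimate follows.
\end{proof}

\begin{proposition}\label{prop:gap}
Let $0<\sigma<1$ and $\eta:=\ell^{-\sigma}$, and assume $\log d_X\les\ell^{1-\sigma}/(8\dta)$. Suppose that the Chern roots $a_1\les\dots\les a_\dta$ are integers and that, for each $m<\dta$,
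$$
\text{either}\quad a_m\les1/\eta\qquad\text{or}\qquad a_{m+1}\ges(1+\eta)\,a_m .
$$
Then $X$ is a complete intersection.
\end{proposition}

\begin{proof}
Otherwise, by Theorem~\ref{thm:crit}, there is a torsion-free quotient of $\eN$ of some rank $m<\dta$ and degree $k\les A-1$, where $A:=a_1+\dots+a_m$. Note that $A\les\dta a_m\les\dta d_X$. Put $n=\ell-\dta$ and $R=\binom\dta m\ges2$, and let $(s_j)$ be the sequence of Lemma~\ref{lm:seq}. We claim that
\begin{equation}\label{eq:gap}
1\les A\,(4n)^R\,(1+\eta/\dta)^{-(n-R)}.
\end{equation}

\noindent\underline{Case $a_m\les1/\eta$.}\quad Apply Lemma~\ref{lm:rec} to $(s_j)$, with $M=1$, $\kappa=A-1$ and $B=A$. Since $A\les\dta/\eta$, we have $\kappa/B\les(1+\eta/\dta)^{-1}$, which gives~\eqref{eq:gap}.\smallskip

\noindent\underline{Case $a_{m+1}\ges(1+\eta)a_m$.}\quad The roots of $g_m(T)/(T-A)$ are at least
$$
A+a_{m+1}-a_m\ges A(1+\eta/\dta).
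$$
The sequence $t_j:=s_{j+1}-As_j$, $0\les j\les n-1$, is recurrent for this polynomial and satisfies $|t_j|\les A^{j+1}$. Since $|t_0|=A-k\ges1$, Lemma~\ref{lm:rec} with $M=\kappa=A$ gives~\eqref{eq:gap}.\smallskip

Taking logarithms in~\eqref{eq:gap}, we find
$$
\frac{\ell^{1-\sigma}}{4\dta}\les\frac{(n-R)\,\eta}{2\dta}\les\log(\dta d_X)+2^\dta\log(4\ell).
$$
For large $\ell$ this contradicts the bound on $d_X$.
\end{proof}


\section{Integrality of the Chern roots}\label{sct:num}

\subsection{Congruences}
The restrictions which Steenrod operations impose on Chern classes are classical; see for instance Adams--Mahmud~\cite{am}. For rank-two bundles on projective spaces, the next lemma is proved in~\cite{efg} by means of the Riemann--Roch formula.

\begin{lemma}\label{lm:steenrod}
Let $Y$ be a compact manifold and $h\in H^2(Y;\mbb Z)$. Let $\eE$ be a complex topological vector bundle of rank $r\ges2$ with $c_i(\eE)=c_ih^i$ in $H^*(Y;\mbb Z)$, where $c_i\in\mbb Z$. Suppose $p>r$ is a prime such that $h^{p+r-1}\neq0$ in $H^*(Y;\mbb F_p)$. Then $T^r-c_1T^{r-1}+\dots+(-1)^rc_r$ is a product of linear factors modulo $p$.
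\end{lemma}

\begin{proof}
Let $\nu_k\in\mbb Z$ be the sum of the $k$-th powers of the roots of the polynomial, so that $\nu_kh^k$ is the $k$-th Newton class of $\eE$. On a class $x$ of degree two, the first Steenrod power acts by $P^1(x^k)=kx^{k+p-1}$. We compute $P^1(\nu_kh^k)$ directly and by the splitting principle, and obtain
$$
k\,\nu_k\,h^{k+p-1}=k\,\nu_{k+p-1}\,h^{k+p-1}.
$$
Hence $\nu_{k+p-1}\equiv\nu_k\pmod p$ for $1\les k\les r$.

Let $\alpha_j$ be the distinct roots in $\overline{\mbb F}_p$, with multiplicities $m_j$. The congruences say that
$$
\sum_jm_j(\alpha_j^p-\alpha_j)\,\alpha_j^{k-1}=0,\qquad 1\les k\les r.
$$
Since $0<m_j<p$, the Vandermonde determinant yields $\alpha_j^p=\alpha_j$ for all $j$.
\end{proof}

\begin{proposition}\label{prop:cong}
The Chern roots of $X$ satisfy $|a_i|=O(d_X)$. The polynomial $f_X$ is a product of linear factors modulo every prime $p$ with $\dta<p\les\ell/3$ and $p\nmid d_X$.
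\end{proposition}

\begin{proof}
Put $n=\lceil\ell/2\rceil$. We first find an embedding $\iota:\mbb P^n\to V$ with $\iota^*\eO_V(1)=\eO(e)$ and $e\in\{1,2\}$. As $\ell$ is large, $V$ is an ordinary or isotropic Grassmannian of $k$-planes. Let $W$ be the whole vector space in the first case, and a maximal isotropic subspace in the second; thus $\dim W\ges\ell$.
\begin{itemize}[leftmargin=4ex]
\item
If $k<\dim W$, then $V$ contains $\Gr(k;W)$, which contains linear spaces of dimensions $k$ and $\dim W-k$. One of these numbers is at least $n$.
\item
If $k=\dim W=\ell$, choose an isotropic subspace $W'$ dual to $W$. Send a hyperplane $H\subset W$ to $H\oplus(H^\perp\cap W')$. This embeds $\mbb P^{\ell-1}$ in $V$, if in type $D$ we take $W$ in the family opposite to $V$. The Pl\"ucker line bundle pulls back to $\eO(2)$.
\end{itemize}
We compose $\iota$ with a general element of $G$. By Kleiman's transversality theorem, $Y:=\iota^{-1}(X)$ is smooth of codimension $\dta$, with normal bundle $\iota^*\eN$. Its degree is $d_Y=e^\dta d_X$. By Remark~\ref{rmk:asmp}(i), it is connected and $c_i(\iota^*\eN)=e^ic_ih^i$ holds in integral cohomology, where $h$ is the hyperplane class.

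For $p$ as in the statement we have $p\nmid d_Y$ and $p+\dta-1\les\dim Y$. Thus $h^{p+\dta-1}$ is non-zero modulo $p$, and Lemma~\ref{lm:steenrod} gives the second assertion.

A general curve section of $Y$ has genus $g$ with
$$
d_Y(ec_1-\dta-2)=2g-2\les d_Y(d_Y-3).
$$
Hence $c_1=O(d_X)$. The Schur classes of a globally generated bundle are non-negative, so $0\les c_i\les c_1^i$. It follows that $|a_i|\les2c_1$.
\end{proof}

\subsection{Numerical complete intersections}

\begin{definition}\label{def:Z}
Let $1/2\les\sigma<1$. We denote by $Z(\dta,\sigma)$ the following property. Every Galois extension $K\neq\mbb Q$ of $\mbb Q$, whose group embeds in the symmetric group $S_\dta$, contains a Galois extension $F\neq\mbb Q$ whose Dedekind zeta function has no zeros in $\re s>\sigma$.
\end{definition}

We use the following recent result.

\begin{thm-nono}[\cite{qrh}]
No Dirichlet $L$-function, including the Riemann zeta function, has a zero in the half-plane $\re s>7/8$.
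\end{thm-nono}

\begin{lemma}\label{lm:Z}
The property $Z(\dta,7/8)$ holds for $\dta\les4$.
\end{lemma}

\begin{proof}
The group $S_4$ is solvable, so $K$ contains an abelian extension $F\neq\mbb Q$. The zeta function of $F$ is a product of Dirichlet $L$-functions.
\end{proof}

The generalized Riemann hypothesis implies $Z(\dta,1/2)$ for all $\dta$. Zero-free half-planes over further number fields are studied in~\cite{liu}; we do not use them.

\begin{theorem}\label{thm:num}
Let $\dta\les4$ and $\sigma=7/8$ or, more generally, assume $Z(\dta,\sigma)$. There is $\veps=\veps(\dta,\sigma)>0$ such that, if
\begin{equation}\label{eq:range}
d_X\les\exp(\veps\,\ell^{1-\sigma}),
\end{equation}
the Chern roots of $X$ are positive integers. In this case $X$ has the same class, Hilbert polynomial and Chern numbers as a smooth complete intersection of type $(a_1,\dots,a_\dta)$ in $V$.
\end{theorem}

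\begin{proof}
By Proposition~\ref{prop:cong}, we can apply Proposition~\ref{prop:split} to $f_X$, with $x=\ell/3$, $b=d_X$ and $H=O(d_X)$. So the roots are integers, and they are positive by Remark~\ref{rmk:asmp}(iii). We have
$$
[X]=\prod_i(a_i\chi),\qquad c(\eT_X)=c(\eT_V)\cdot\prod_i(1+a_i\chi)^{-1}\big|_X .
$$
These formulas determine the Chern numbers and, by Riemann--Roch, the Hilbert polynomial.
\end{proof}

\begin{corollary}\label{cor:bundles}
There is $\veps>0$ such that the following hold for large $n$.
\begin{enumerate}
\item
Let $\eE$ be a vector bundle of rank $r\les4$ on $\mbb P^n$ with $|c_i(\eE)|\les\exp(\veps n^{1/8})$ for all $i$. Then $\eE$ has the Chern classes of a direct sum of line bundles. If it is semi-stable, then $\eE\cong\eO(a)^{\oplus r}$.
\item
A stable rank-two bundle on $\mbb P^n$ satisfies $4c_2-c_1^2>\exp(\veps n^{1/8})$.
\end{enumerate}
\end{corollary}

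\begin{proof}
(i) The roots $a_i$ are integers by Lemma~\ref{lm:steenrod} and Proposition~\ref{prop:split}, applied with $x=n-3$. If $\eE$ is semi-stable, Bogomolov's inequality $r\sum a_i^2\les(\sum a_i)^2$ forces them to be equal. We conclude as in Step 2 of the proof of Theorem~\ref{thm:crit}.

(ii) After a twist, $c_1\in\{0,1\}$, and then $0\les c_2\les4c_2-c_1^2$. Now apply (i).
\end{proof}

\begin{remark}
The Riemann--Roch formula cannot give a bound beyond $\exp(O(n\log n))$ in (ii). Indeed, take $c_1=0$ and $c_2=n!$, with roots $\pm\alpha$. For each $k\in\mbb Z$, the expression
$$
\binom{\alpha+k}{n}+\binom{-\alpha+k}{n}-2\binom kn
$$
is $1/n!$ times an integer polynomial in $\alpha^2=-n!$ without constant term. So Schwarzenberger's conditions are satisfied.
\end{remark}


\section{Application to Hartshorne's problem}\label{sct:hart}

\subsection{Individual degrees}
From now on, we decrease the constant of Theorem~\ref{thm:num} so that $\veps\les1/(8\dta)$.

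\begin{theorem}\label{thm:ci}
Let $\dta,\sigma$ be as in Theorem~\ref{thm:num}, and let $d_X$ satisfy~\eqref{eq:range}. Suppose $X$ is not a complete intersection. Then $\eN$ is not semi-stable, and there are two consecutive Chern roots $a=a_m$ and $b=a_{m+1}$ such that
\begin{equation}\label{eq:close}
\ell^{\sigma}<a\les b<(1+\ell^{-\sigma})\,a .
\end{equation}
In particular, $d_X$ is divisible by a product $ab$ of two such integers.
\end{theorem}

\begin{proof}
The Chern roots are integers by Theorem~\ref{thm:num}. If $\eN$ were semi-stable, a torsion-free quotient of rank $m$ would have degree at least $mc_1/\dta\ges a_1+\dots+a_m$, and Theorem~\ref{thm:crit} would apply. The second assertion is Proposition~\ref{prop:gap}.
\end{proof}

\begin{corollary}\label{cor:density}
Let $\dta\les4$ and $D\les\exp(\veps\ell^{1/8})$. At most $\ell^{-3/4}D$ integers $d\les D$ are degrees of subvarieties $X$ which are not complete intersections. None of them is prime.
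\end{corollary}

\begin{proof}
Put $\eta=\ell^{-7/8}$. For a given $a>1/\eta$, at most $2\eta a$ integers $b$ satisfy~\eqref{eq:close}. Each product $ab$ has at most $D/a^2$ multiples up to $D$. So the number of exceptional degrees is at most
$$
\sum_{2\les a\les\sqrt D}\frac{2\eta D}{a}\les\eta D\log D\les\ell^{-3/4}D.
$$
A prime has no divisor of the form $ab$ with $a,b>1$.
\end{proof}

\subsection{Almost all degrees in codimension two}
In this subsection $\dta=2$, and we make no use of~\cite{qrh}. We put $\Delta:=4d_X-c_1^2$. The first case in the next proof is due to Schneider~\cite{sch}; see~\cite{halic} for homogeneous varieties.

\begin{lemma}\label{lm:disc}
Suppose that $\log d_X\les\ell$ and that $X$ is not a complete intersection. Then
$$
|\Delta|^{1/2}=O\big(d_X^{1/2}\cdot\log(2d_X)/\ell\big).
$$
\end{lemma}

\begin{proof}
Put $n=\ell-2$. We may suppose $\Delta\neq0$.\smallskip

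\noindent\underline{Case $\Delta>0$.}\quad The roots are $d_X^{1/2}e^{\pm it}$, with $0<t\les\pi/2$. The Segre classes of $\eN$ are non-negative, which means that $\sin(j+1)t\ges0$ for $j\les n$. Hence $t\les\pi/(n+1)$, and $\Delta^{1/2}=2d_X^{1/2}\sin t$ has the required size.\smallskip

\noindent\underline{Case $\Delta<0$.}\quad The roots $0<a<b$ are real. By Theorem~\ref{thm:crit}, $\eN$ has a torsion-free quotient of rank one and degree $0\les k<a$. For the sequence of Lemma~\ref{lm:seq}, the recurrence gives
$$
0\les(b-a)\,s_n=(b-k)\,a^n-(a-k)\,b^n .
$$
The product $(a-k)(b-k)=f_X(k)$ is a positive integer, so
$$
(b/a)^n\les\frac{b-k}{a-k}\les b^2=O(d_X^2).
$$
Thus $\log(b/a)=O(\log(2d_X)/\ell)$. It remains to note that $|\Delta|^{1/2}=d_X^{1/2}\big(\sqrt{b/a}-\sqrt{a/b}\,\big)$.
\end{proof}

To count the possible discriminants we follow Linnik's treatment of the least quadratic non-residue (see~\cite[Chapter 7]{ik}). We use Heath-Brown's quadratic large sieve~\cite[Theorem 1]{hb}, in its dual form: for every $\gamma>0$ and all complex numbers $z_v$,
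\begin{equation}\label{eq:hb}
\sideset{}{^*}\sum_{u\les M}\ \Big|\sideset{}{^*}\sum_{v\les M}z_v\Big(\frac uv\Big)\Big|^2\les C_\gamma\, M^{1+\gamma}\sideset{}{^*}\sum_{v\les M}|z_v|^2 .
\end{equation}
Here the sums run over positive, odd, square-free integers.

\begin{theorem}\label{thm:sieve}
Let $0<\theta<1/2$ and $1\les D\les\exp(\ell^\theta)$. The number of integers $d\les D$ for which some smooth $X\subset V$ of class $d\cdot\chi^2$ is not a complete intersection is
$$
O\big(D^{1/2}+D\,\ell^{\theta-1/2}\big).
$$
\end{theorem}

\begin{proof}
Consider such an $X$. Its degree is determined by the pair $(c_1,\Delta)$. By Lemma~\ref{lm:disc}, we have $|\Delta|^{1/2}=O(D^{1/2}\ell^{\theta-1})$. In particular, $|\Delta|\les D$ and $c_1=O(D^{1/2})$. The pairs with $\Delta=0$ account for $O(D^{1/2})$ degrees.

For the other pairs, write $-\Delta=uw^2$ with $u$ square-free and $w\ges1$, and let $\mathcal U$ be the set of all $u$ which occur. For a given $u$ there are $O(D^{1/2}\ell^{\theta-1}|u|^{-1/2})$ choices of $w$. So the number of pairs is
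$$
O\Big(D\,\ell^{\theta-1}\sum_{u\in\mathcal U}|u|^{-1/2}\Big),
$$
and it suffices to show that the last sum is $O(\ell^{1/2})$.

Put $x=\ell/3$. Let $\mathcal P$ be the set of primes in $[x/2,x]$; its cardinality $\varpi$ has order $x/\log x$. By Proposition~\ref{prop:cong}, we have $\big(\frac up\big)=1$ for all $p\in\mathcal P$ which do not divide $d_X\Delta$. As $|d_X\Delta|\les D^2$, this leaves at most $\ell^\theta$ exceptional primes for each $u\in\mathcal U$.

Let $1\les k\les\ell^\theta$, and let $v$ run over the products of $k$ distinct primes of $\mathcal P$. For $u\in\mathcal U$, the proportion of those $v$ which have an exceptional factor is at most $k\ell^\theta/\varpi\les1/4$, because $\theta<1/2$. Therefore
$$
\sum_v\Big(\frac uv\Big)\ges\frac12\binom\varpi k .
$$
Write $u=u_0u'$, with $u_0\in\{\pm1,\pm2\}$ and $u'$ positive and odd. Fix $\gamma>0$ with $\theta':=\theta+2\gamma<1/2$. For each $u_0$, apply~\eqref{eq:hb} with $M=x^k$, taking $z_v=\big(\frac{u_0}v\big)$ on our products and $z_v=0$ elsewhere. We obtain
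$$
\#\{u\in\mathcal U:|u|\les x^k\}\les16\,C_\gamma\,x^{k(1+\gamma)}\binom\varpi k^{-1}
\les16\,C_\gamma\Big(\frac{k\,x^{1+\gamma}}{\varpi}\Big)^k\les16\,C_\gamma\,x^{k\theta'} .
$$
Every $u\in\mathcal U$ satisfies $x^{k-1}\les|u|\les x^k$ for some $1\les k\les\ell^\theta$. Consequently,
$$
\sum_{u\in\mathcal U}|u|^{-1/2}\les16\,C_\gamma\sum_{k\ges1}x^{k\theta'-(k-1)/2}=O(x^{\theta'}),
$$
which is $O(\ell^{1/2})$.
\end{proof}


\appendix

\section{Completely split primes}\label{sct:primes}

The argument below is the standard passage from a zero-free region to a small non-split prime. It goes back to Ankeny~\cite{ank}, who assumed the Riemann hypothesis. We include it because we must allow a set of exceptional primes.

\begin{proposition}\label{prop:split}
Assume $Z(\dta,\sigma)$. There are constants $\kappa>0$ and $x_0$, depending only on $\dta$ and $\sigma$, with the following property. Let $f\in\mbb Z[T]$ be monic of degree $\dta$, with roots of modulus at most $H$, where $H\ges2$. Let $b$ be a positive integer and $x\ges x_0$. Suppose that:
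\begin{itemize}[leftmargin=4ex]
\item $f$ is a product of linear factors modulo each prime $p\in[x/2,x]$ which does not divide $b$;
\item $\log(bH)\les\kappa\, x^{1-\sigma}$.
\end{itemize}
Then all the roots of $f$ are integers.
\end{proposition}

\begin{proof}
Suppose not, so that the splitting field $K$ of $f$ differs from $\mbb Q$. Let $F\subset K$ be as in Definition~\ref{def:Z}. Its degree $m$ satisfies $2\les m\les\dta!$; let $D_F$ be the absolute value of its discriminant.

Let $M$ be the absolute value of the discriminant of the square-free part of $f$. Then $1\les M\les(2H)^{\dta^2}$, and the primes not dividing $M$ are unramified in $K$. By~\cite[Proposition~6]{serre},
$$
\log D_F\les m\log M+m\log m=O(\log H).
$$
The primes $p\in[x/2,x]$ not dividing $bM$ split completely in $K$, hence in $F$.

Fix a smooth function $w\ges0$, supported in $[1/2,1]$, with integral one. Let $\tilde w(s)=\int w(t)t^{s-1}dt$ be its Mellin transform. Consider the sum over the prime ideals of $F$
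$$
S:=\sum_{\mathfrak p}\sum_{k\ges1}\log({\rm N}\mathfrak p)\cdot w({\rm N}\mathfrak p^k/x).
$$
Keeping only the completely split primes, we deduce from the prime number theorem that
\begin{equation}\label{eq:lower}
S\ges m\,x\,(1+o(1))-O(\log(bH)).
\end{equation}
On the other hand, the explicit formula~\cite[Section 5.5]{ik} gives
$$
S=x-\sum_\rho\tilde w(\rho)\,x^\rho+O(\log D_F),
$$
where $\rho$ runs over the non-trivial zeros of $\zeta_F$. The number of zeros with $|{\rm Im}\,\rho-t|\les1$ is $O(\log D_F+\log(|t|+2))$, by~\cite[Proposition 5.7]{ik}, and $\tilde w$ decays rapidly in the critical strip. Since $\re\rho\les\sigma$, we obtain
\begin{equation}\label{eq:upper}
S=x+O(x^\sigma\log H).
\end{equation}
As $m\ges2$, the estimates~\eqref{eq:lower} and~\eqref{eq:upper} imply $x=O(x^\sigma\log(bH))$ for $x\ges x_0$. This is a contradiction if $\kappa$ is small enough.
\end{proof}


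\end{document}
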